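\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\db}{\bar\partial}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Plurisubharmonic weights and H\"older estimates]{Plurisubharmonic Weights, H\"older Estimates for $\bar\partial$ and Approximation on Pseudoconvex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every smoothly bounded pseudoconvex domain in $\C^n$, the equation $\db u=f$ for $(0,1)$-forms can be solved in H\"older spaces with a loss of $(n-2)/2+\eps$ derivatives. No assumption is made on the type of the boundary or on the existence of Stein neighborhoods. In $\C^2$ the loss is thus arbitrarily small, and for $n\ge3$ the number $(n-2)/2$ is optimal. We also show that if a domain in $\C^3$ has a smooth plurisubharmonic defining function, then every H\"older continuous holomorphic function on it is a uniform limit of functions holomorphic near its closure. Both results rest on a construction which turns a measure on the boundary into a plurisubharmonic weight.
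\end{abstract}
\subjclass[2020]{Primary 32W05, 32E30; Secondary 32U05, 32U20}
\keywords{H\"older estimates, Mergelyan property, relative extremal functions, Monge--Amp\`ere capacity}
\maketitle

\section{Introduction}

This paper concerns two connected problems on a bounded pseudoconvex domain $\Omega\subset\C^n$ with $C^\infty$ boundary. The first is approximation from outside. For plurisubharmonic functions this is well understood. By Sibony \cite{S2} and Forn\ae ss and Wiegerinck \cite{FW}, every plurisubharmonic function that is continuous on $\Ob$ is a uniform limit of functions plurisubharmonic near $\Ob$. Hed and Persson \cite{HP} used the duality between envelopes and Jensen measures to show, on a much larger class of domains, that approximability is decided by the boundary values. The holomorphic model for these results, the Mergelyan property, is harder. It can fail when $\Ob$ has no Stein neighborhood basis \cite{DF2}, and it holds under conditions on the set of weakly pseudoconvex points \cite{FN,BR}. The surveys \cite{Le,FFW} list as open whether it follows from the existence of a Stein neighborhood basis, even a very regular one.

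In both settings, local approximants are obtained by translation. Plurisubharmonic approximants can be glued by taking maxima, but gluing holomorphic ones requires pointwise estimates for the equation $\db u=f$. Such estimates are our second problem. They are known on special classes of domains, for instance those of finite type in $\C^2$ \cite{FK,Ra} and convex domains of finite type \cite{DFF}. On the other hand, a bounded form need not have a bounded solution. This was shown by Sibony \cite{S1} in $\C^3$, by Berndtsson \cite{B2} in $\C^2$, and recently by Du \cite{Du} on domains of finite type. The natural question is therefore how many derivatives must be lost on an arbitrary $\Omega$. Kohn's theorem \cite{Ko} and the Sobolev embedding give a loss of $n+\eps$. We determine the correct number.

\begin{mainthm}\label{thm:A}
Let $\Omega\subset\C^n$, $n\ge2$, be a bounded pseudoconvex domain with $C^\infty$ boundary, and let
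\[
0<\beta<\gamma-\frac{n-2}{2}.
\]
There is a constant $C$ such that for every $\db$-closed $(0,1)$-form $f$ with coefficients in $C^\gamma(\Ob)$, the equation $\db u=f$ has a solution with
\[
\|u\|_{C^\beta(\Ob)}\le C\|f\|_{C^\gamma(\Ob)}.
\]
\end{mainthm}

To state the approximation theorem, let $\Omega_\delta$ be the $\delta$-neighborhood of $\Omega$. Recall that $\Ob$ is \emph{uniformly H-convex} if there is $c>0$ such that, for all small $\delta$, some pseudoconvex open set lies between $\Omega_{c\delta}$ and $\Omega_\delta$.

\begin{mainthm}\label{thm:B}
Let $\Omega$ be as in Theorem \ref{thm:A}, let $f\in C^\gamma(\Ob)$ be holomorphic in $\Omega$, and let $\beta>0$. Assume one of the following:
\begin{enumerate}
\item $\Ob$ is uniformly H-convex and $\beta<\gamma-(n-2)/2$;
\item $n\ge3$, $\Omega$ has a smooth defining function that is plurisubharmonic in a neighborhood of $\Ob$, and $\beta<\gamma-(n-3)/2$.
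\end{enumerate}
Then for all small $\delta$ there is $f_\delta$ holomorphic in $\Omega_\delta$ with $\sup_{\Ob}|f-f_\delta|\le C\delta^\beta$.

In particular, if $\Omega\subset\C^3$ has a defining function as in (2), then every H\"older continuous holomorphic function on $\Omega$ is a uniform limit of functions holomorphic near $\Ob$.
\end{mainthm}

Let us comment on the scope of these theorems. Theorem \ref{thm:A} applies to worm domains and to the counterexamples mentioned above. In $\C^2$ it says that a H\"older continuous form always has a H\"older continuous solution of almost the same exponent, although by \cite{B2} the corresponding statement for the sup norm is false. For $n\ge3$, an elementary example (Example \ref{ex:sharp}) shows that $(n-2)/2$ cannot be lowered. We do not decide the endpoint $\beta=\gamma-(n-2)/2$, and our solution is not given by a linear operator. Theorem \ref{thm:B} puts no restriction on the set of weakly pseudoconvex points. It falls short of the full Mergelyan property, since it says nothing about functions that are merely continuous on $\Ob$.

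The proofs start from duality. To find a solution that is bounded on $\partial\Omega$, it suffices to find, for each probability measure $\mu$ on $\partial\Omega$, a solution that is bounded in $L^2(\mu)$. This solution may depend on $\mu$, and hence so may the weight in H\"ormander's theorem. The passage between weighted $L^2$ estimates and uniform estimates is an old idea, see Rubio de Francia \cite{RdF} and Berndtsson \cite{B1}. The new step is the construction of the weight (Theorem \ref{thm:weight}). We spread $\mu$ over holomorphic cells adapted to the boundary, and add up the relative extremal functions of the level sets of the resulting density. The contribution of large cells is controlled by Monge--Amp\`ere capacity, and that of small cells by local barriers. We then move the weights across the boundary by translations, as in \cite{FW}. Kohn's weight $e^{-t|z|^2}$ lets us patch local solutions without using Stein neighborhoods.

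\section{Notation and tools}

Throughout, $\Omega$ is as in Theorem \ref{thm:A}. We fix a defining function $\rho\in C^\infty(\C^n)$ that equals the signed distance near $\partial\Omega$, with $\Omega_\delta=\{\rho<\delta\}$ for small $\delta$. We let $\nu=\nabla\rho$, viewed as a vector in $\C^n$. We write $\B_r$ for the open ball of radius $r$ about $0$, $|E|$ for the volume of $E$, and
\[
\br{t}=1+|t|,\qquad Hu(\xi)=\sum u_{z_j\bar z_k}\xi_j\bar\xi_k .
\]
The norm of a polynomial is the largest modulus of its coefficients. A number $\eps\in(0,1/4)$ is fixed in Sections \ref{sec:cells} and \ref{sec:weights}. Constants, including those implied by $\lesssim$ and $\asymp$, may depend on $\Omega$ and $\eps$, but never on boundary points, scales or measures. All scales $s,\delta$ are assumed to be sufficiently small.

We use the following standard facts.

\smallskip\noindent\textbf{(F1)} (H\"ormander \cite{Ho}, see also \cite[Chapter VIII]{De}.) Let $D$ be a pseudoconvex open set, $\Psi$ plurisubharmonic on $D$, and $\phi$ smooth and strictly plurisubharmonic on $D$. Let $e$ be a smooth $\db$-closed $(0,1)$-form with $|e(\bar\xi)|^2\le h\,H\phi(\xi)$ for all $\xi$. Then $e=\db u$ for a smooth $u$ with
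\[
\int_D|u|^2\exp(-\phi-\Psi)\le\int_D h\exp(-\phi-\Psi).
\]

\smallskip\noindent\textbf{(F2)} (Diederich and Forn\ae ss \cite{DF1}.) For all small $\eta>0$ there is a continuous plurisubharmonic function $\varphi$ on $\Omega$ with $-\varphi\asymp|\rho|^\eta$.

\smallskip\noindent\textbf{(F3)} (Bedford and Taylor \cite{BT}.) Let $\capa(E)$ be the supremum of $\int_E(dd^cu)^n$ over plurisubharmonic $u$ on $\Omega$ with $-1\le u\le0$. For open $U\Subset\Omega$, the relative extremal function
\[
h_U=\sup\{u \text{ plurisubharmonic on }\Omega:\ u\le0,\ u\le-1\text{ on }U\}
\]
is plurisubharmonic, tends to $0$ at $\partial\Omega$, and has total Monge--Amp\`ere mass $\capa(U)$. The comparison principle on the sets $\{h_U<tu\}$ gives
\begin{equation}\label{eq:cap}
\capa(\{h_U<-t\})\le t^{-n}\capa(U),\qquad 0<t<1.
\end{equation}

\smallskip\noindent\textbf{(F4)} (Weak Harnack inequality.) Let $W\ge0$ be superharmonic on $\Omega$. Consider two balls in $\Omega$ with radii $\asymp\delta$, at distance $\gtrsim\delta$ from $\partial\Omega$ and $\lesssim\delta$ from each other. Then the averages of $W$ over the two balls are comparable.

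\smallskip\noindent\textbf{(F5)} (Interior estimate.) For $k\ge0$ and $u$ smooth on $\B_1$,
\[
\|u\|_{C^k(\B_{1/2})}\lesssim\|u\|_{L^2(\B_1)}+\|\db u\|_{C^k(\B_1)}.
\]

Duality enters through the following form of the minimax theorem.

\begin{lem}\label{lem:minimax}
Let $F_1,\dots,F_q$ be real convex functions on a convex set $\mathcal A$, and let $C>0$. Suppose that for every probability vector $\lambda$ there is $u\in\mathcal A$ with $\sum\lambda_jF_j(u)\le C$. Then there is $u\in\mathcal A$ with $\max_jF_j(u)\le2C$.
\end{lem}
\begin{proof}
Otherwise the convex set of all $t\in\mathbb R^q$ that majorize some $(F_j(u))_j$ is disjoint from $\{\max t_j<2C\}$. A separating functional, suitably normalized, is a probability vector that violates the hypothesis.
\end{proof}

\section{Cells at the boundary}\label{sec:cells}

In this section we attach to each boundary point and each scale $s$ a holomorphic image of a ball on which $|\rho|\lesssim s$. Either its volume is almost as large as $s^n$, or the boundary is close there to a model of finite type. The normal form in the proof is that of Catlin \cite{Ca} and Cho \cite{Cho}. Put $m=n-1$ and write points as $(z,w)=(z',z_m,w)\in\C^{m-1}\times\C\times\C$.

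\begin{lem}\label{lem:cells}
There are $\sigma>0$ and $N$ with the following property. For every $x\in\partial\Omega$ and small $s>0$ there is a polynomial automorphism $\Phi=\Phi_{x,s}$ of $\C^n$, with $\Phi(0)=x$ and with $\Phi^{\pm1}$ of bounded degree, such that, with $v(x,s)=|\det\Phi'|^2$:
\begin{enumerate}
\item[(a)] $s^{-1}\rho\circ\Phi=\re w+P(z)+O(s^\sigma)$ in $C^2(\B_5)$, where $P$ is a polynomial of degree at most $N$ and of bounded norm;
\item[(b)] $|\Phi'|\lesssim s^\sigma$ and $|(\Phi')^{-1}|\lesssim1/s$ on $\B_5$;
\item[(c)] $v(x,s)\gtrsim s^{n+1}$, and $v(x,s')\lesssim(s'/s)^{n+1}v(x,s)$ for $s\le s'$;
\item[(d)] if $v(x,s)<s^{n+\eps}$, then $P=|z'|^2+p(z_m)$, where $p$ has no harmonic terms, $1/2\le\|p\|\le2$, and $\Delta p\ge0$ for $|z_m|\le5$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell_1\ge\dots\ge\ell_m\ge0$ be the Levi eigenvalues at $x$. After a rigid motion and a substitution $w\mapsto w+q(z)$ with $\deg q\le3$, we have
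\begin{align}
\rho(z,w)&=\re w+\rho(z,0)+\re\bigl(w\,g(z,w)\bigr),\qquad g(0)=0,\label{eq:form}\\
\rho(z,0)&=\sum\ell_i|z_i|^2+2\re\sum c_{ijk}z_i\bar z_jz_k+O(|z|^4),\notag
\end{align}
where $c_{ijk}=c_{kji}$, and all derivatives of $\rho$ and $g$ are uniformly bounded.

Let $\xi\in\C^m$ be a unit vector and $\Lambda=\sum\ell_i|\xi_i|^2$. Above each small $z$ there is a boundary point with $w=O(|z|^2)$. At this point there is a complex tangent vector $(\xi,\xi_w)$ with $\xi_w=O(\Lambda^{1/2}|z|+|z|^2)$. Pseudoconvexity gives
\[
0\le\Lambda+4\re\sum c_{ijk}\xi_i\bar\xi_jz_k+C(\Lambda^{1/2}|z|+|z|^2).
\]
Hence $|\sum_{i,j}c_{ijk}\xi_i\bar\xi_j|\lesssim\Lambda^{1/2}$, and by polarization
\begin{equation}\label{eq:cubic}
|c_{ijk}|\lesssim\ell_i^{1/2}+\ell_j^{1/2}.
\end{equation}
Put $\ell=\ell_{m-1}$ if $n\ge3$, and $\ell=1$ if $n=2$. Fix an integer $N>4/\eps$, and put $\vartheta=2/N$ and $\sigma=\eps\vartheta/(N+2)^2$.

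\smallskip\emph{Case 1: $\ell^2\le s^{1-\eps}$.} Here $n\ge3$. Dilate $w$ by $s$, the variables $z_1,\dots,z_{m-2}$ by $s^{1/2}$, and $z_{m-1},z_m$ by $s^{(1+\eps)/4}$. The quadratic part of $\rho(z,0)$ becomes $O(s)$. By \eqref{eq:cubic}, all other terms except $\re w$ become $O(s^{1+\eps/2})$ in $C^2(\B_5)$. So (a) and (b) hold. Moreover $v(x,s)=s^{n+\eps}$, so (d) is vacuous.

\smallskip\emph{Case 2: $\ell^2>s^{1-\eps}$.} Put $\tilde s=s/\ell^2$, so that $s\lesssim\tilde s<s^\eps$. Substitute
\[
w=\ell^2\omega,\qquad z_i=d_i\zeta_i,\qquad d_i=\ell\,\ell_i^{-1/2}\ \ (i<m),\qquad d_m=\ell^{1/2}.
\]
We have $d_i\le\ell^{1/2}$ and $\ell_i^{1/2}d_i\lesssim\ell$. Hence, by \eqref{eq:cubic}, the function $\rho_1=\rho/\ell^2$ has uniformly bounded derivatives of every order in $(\zeta,\omega)$. It again has the form \eqref{eq:form}, and the quadratic part of $\rho_1(\zeta,0)$ is $|\zeta'|^2+(\ell_m/\ell)|\zeta_m|^2$.

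For $k=3,\dots,N$ in turn, we make substitutions $\zeta_i\mapsto\zeta_i+c_i\zeta_m^{k-1}$ for $i<m$, and $\omega\mapsto\omega+q_k(\zeta)$ with $q_k$ homogeneous of degree $k$. They can be chosen, with bounded coefficients, to remove from $\rho_1(\zeta,0)$ the terms $\bar\zeta_i\zeta_m^{k-1}$ with their conjugates, and the pluriharmonic terms of degree $k$. Terms of lower degree are not affected. We arrive at
\[
\rho_1(\zeta,0)=|\zeta'|^2+b_0(\zeta_m)+\re\sum_{i=1}^{m-1}\zeta_ib_i(\zeta_m)+O\bigl(|\zeta'|^2|\zeta|+|\zeta|^{N+1}\bigr),
\]
where the $b_i$ are polynomials in $\zeta_m,\bar\zeta_m$ of bounded norm and without harmonic terms.

Let $\tau$ be the largest number in $(0,\tilde s^\vartheta]$ for which
\[
\tilde b_0=\tilde s^{-1}b_0(\tau\,\cdot)\quad\text{and}\quad\tilde b_i=\tilde s^{-1/2}b_i(\tau\,\cdot)\quad(i\ge1)
\]
have norm at most $1$. Then $\tau\gtrsim\tilde s^{1/2}$. We define $\Phi$ by the final dilation $\omega=\tilde sw$, $\zeta'=\tilde s^{1/2}z'$, $\zeta_m=\tau z_m$, where $(z,w)$ now denote the new variables. Then (b) holds, and
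\begin{equation}\label{eq:vol}
v(x,s)=\frac{\ell\,s^n\tau^2}{\ell_1\cdots\ell_{m-1}}\gtrsim s^n\tau^2\gtrsim s^n\tilde s.
\end{equation}

Let $t=\tilde s^{-\vartheta/(N+2)^2}\ge s^{-\sigma}$ and $T=t^{N+1}$. In $C^2(\B_T)$ we have
\[
s^{-1}\rho\circ\Phi=\re w+P_1(z)+O(T^{N+1}\tilde s^\vartheta),
\]
where $P_1=|z'|^2+\tilde b_0(z_m)+\re\sum_{i\ge1} z_i\tilde b_i(z_m)$. Above each $z$ with $|z|\le t$ there is a boundary point in $\B_T$, and its complex tangent space is a graph over $\C^m$ of slope $O(t^N)$. Pseudoconvexity shows that the complex Hessian of $P_1$ is at least $-Ct^{2N}T^{N+1}\tilde s^\vartheta\ge-C/t$ for $|z|\le t$. In particular,
\[
\Delta\tilde b_0(z_m)+\re\sum_{i\ge1}z_i\,\Delta\tilde b_i(z_m)\ge-C/t,\qquad|z|\le t .
\]
Taking $|z_m|\le1$ and $|z'|=t/2$ gives $\|\tilde b_i\|\lesssim1/t$ for $i\ge1$, because these polynomials have no harmonic terms. Taking $z'=0$ shows that $p=\tilde b_0+Ct^{-1}|z_m|^2$ is subharmonic for $|z_m|\le5$. So (a) holds with $P=|z'|^2+p$.

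If $\tau=\tilde s^\vartheta$, then \eqref{eq:vol} gives $v(x,s)\ge s^{n+\eps}$, since $2\vartheta<\eps$. Otherwise one of the $\tilde b_i$ has norm $1$, and this can only be $\tilde b_0$. This proves (d).

\smallskip
The first inequality in (c) is now clear. So is the second when $s$, and hence $s'$, falls under Case 1. If both fall under Case 2, then $\tau$ grows by a factor at most $(s'/s)^{1/2}$, and we use the formula in \eqref{eq:vol}. If only $s$ falls under Case 2, then $\ell^2\le(s')^{1-\eps}$, and \eqref{eq:vol} gives $v(x,s)\gtrsim s^{n+1}(s')^{\eps-1}=(s/s')^{n+1}v(x,s')$.
\end{proof}

\begin{defin}
We call $B_r(x,s)=\Phi_{x,s}(\B_r)$ a \emph{cell}, and put $B_0(x,s)=\{x\}$. The pair $(x,s)$ is \emph{short} if $v(x,s)<s^{n+\eps}$.
\end{defin}

For $0\le r<r'\le5$, the cell $B_{r'}(x,s)$ has volume $|\B_{r'}|v(x,s)$ and diameter $\lesssim s^\sigma$, and $|\rho|\lesssim r's$ on it. By (b),
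\begin{equation}\label{eq:nbhd}
B_{r'}(x,s)\text{ contains the $c(r'-r)s$-neighborhood of }B_r(x,s).
\end{equation}
We fix $a\in(0,1/3)$ so small that $|\rho|<js$ on $B_{ja}(x,s)$ for $j=1,2,3$, and we write $Q(x,s)=B_a(x,s)$. Any smaller $a$ would serve as well.

Applying (F5) to $u\circ\Phi_{x,\delta}$ gives
\begin{equation}\label{eq:point}
\sup_{B_{a/2}(x,\delta)}|u|\lesssim\Bigl(\frac1{v(x,\delta)}\int_{Q(x,\delta)}|u|^2\Bigr)^{1/2}+\delta^\sigma\sup_{Q(x,\delta)}|\db u| .
\end{equation}
By \eqref{eq:nbhd}, there are $\theta\in(0,1/2)$ and finite sets $\mathcal N_\delta\subset\partial\Omega$ such that
\begin{equation}\label{eq:net}
\{|\rho|<2\theta\delta\}\subset\bigcup_{x\in\mathcal N_\delta}B_{a/2}(x,\delta).
\end{equation}

The cell of a short pair has two further properties. It contains no long cells of a much smaller scale, and it carries a barrier.

\begin{lem}\label{lem:engulf}
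Let $(x,s)$ be short, and let $s$ and $s'/s$ be sufficiently small. If $y\in\partial\Omega$ and the set $\Phi_{x,s}^{-1}(B_1(y,s'))$ meets $\B_4$, then its diameter is at most $1/4$.
\end{lem}
\begin{proof}
The map $G=\Phi_{x,s}^{-1}\circ\Phi_{y,s'}$ is polynomial of bounded degree. Let $\zeta_0\in\B_1$ satisfy $G(\zeta_0)\in\B_4$. If the conclusion fails, there is $t\in(0,2)$ such that $\tilde G(\zeta)=G(\zeta_0+t\zeta)$ satisfies $\sup_{\B_1}|\tilde G-\tilde G(0)|=1/8$. Moreover $|s^{-1}\rho\circ\Phi_{x,s}\circ\tilde G|\lesssim s'/s$ on $\B_1$.

Suppose this happens along a sequence with $s\to0$ and $s'/s\to0$. In the limit we obtain a nonconstant polynomial map $(g',g_m,g_w)$ and a polynomial $p$ as in (d) such that
\[
\re g_w+|g'|^2+p(g_m)=0\quad\text{and}\quad|g_m|<5\qquad\text{on }\B_1 .
\]
All three terms are subharmonic, so each is harmonic. Hence $g'$ is constant. So is $g_m$, since $\Delta p$ does not vanish on any open set. Then $g_w$ is constant too, a contradiction.
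\end{proof}

\begin{lem}\label{lem:barrier}
There is $\eta_0>0$ with the following property. If $(x,s)$ is short and the open set $U\Subset\Omega$ does not meet $B_1(x,s)$, then
\[
|h_U(y)|\lesssim(|y-x|/s)^{\eta_0}+s^{\eta_0},\qquad y\in\Omega .
\]
\end{lem}
\begin{proof}
We work in the coordinates given by $\Phi_{x,s}$ and put $\tilde\rho=s^{-1}\rho\circ\Phi_{x,s}$. Let $0<\eta<1$. By the Remez inequality, the set $\{|z_m|<2:\Delta p<2\eta^{2N}\}$ has area $\lesssim\eta^2$. Choose a smooth function $0\le\chi\le1$ supported in this set and equal to $1$ on $\{|z_m|\le1:\Delta p\le\eta^{2N}\}$. Its logarithmic potential $\psi$, normalized by $\psi_{z_m\bar z_m}=\chi$, satisfies $|\psi|\lesssim\|\chi\|_{L^2}\lesssim\eta$ on the unit disk. Put
\[
b=4\eta^{-2N}\tilde\rho+\psi(z_m)-|z|^2+c_1\re w^2+\eta(|z|^2+|w|^2).
\]
The function $4\eta^{-2N}P+\psi-|z|^2$ is plurisubharmonic on $\B_1$. By (a), so is $b$, provided that $\eta^{2N+1}\ge C_1s^\sigma$.

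On $\B_1$ we have
\[
\re w^2\le2|\re w|-|w|^2\le2|\tilde\rho|+C|z|^2+Cs^\sigma-|w|^2 .
\]
Thus, if $c_1>0$ is a small constant, then $b\le C_2\eta-c_1(|z|^2+|w|^2)$ on $\B_1\cap\{\tilde\rho<0\}$. It follows that $\max\{(b-C_2\eta)/c_1,-1\}$, extended by $-1$ outside the cell, is plurisubharmonic on $\Omega$ and competes in the definition of $h_U$.

Let $d=|y-x|/s$, which we may assume to be small. By \eqref{eq:nbhd}, $|\Phi_{x,s}^{-1}(y)|\lesssim d$. Hence $|h_U(y)|\lesssim\eta^{-2N}d+\eta$. Now choose $\eta^{2N+1}=d+C_1s^\sigma$.
\end{proof}

\section{Plurisubharmonic weights}\label{sec:weights}

We now construct the weights. They are powers $W^q$ of positive plurisuperharmonic functions, so that $-\log W^q$ is plurisubharmonic. We first compare volume with capacity near the boundary.

\begin{lem}\label{lem:volcap}
For $q>n$, open $U\Subset\Omega$ and small $s>0$,
\[
\int_{\{-s<\rho<0\}}|h_U|^q\le C_q\,s^2\capa(U).
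\]
\end{lem}
\begin{proof}
Pseudoconvexity gives $H\rho(\xi)\ge-C|\rho||\xi|^2-C|\partial\rho(\xi)||\xi|$ on $\Omega$. Hence
\[
H(e^{\rho/s})(\xi)\ge e^{\rho/s}\Bigl(\frac{|\partial\rho(\xi)|^2}{2s^2}-C\br{\rho/s}|\xi|^2\Bigr).
\]
So for a large constant $C$, the functions $u_s=e^{\rho/s}+C|z|^2$ are plurisubharmonic and uniformly bounded on $\Omega$, and $(dd^cu_s)^n\gtrsim s^{-2}dV$ on $\{-s<\rho<0\}$. Therefore $|E|\lesssim s^2\capa(E)$ for Borel subsets $E$ of this shell. Now integrate \eqref{eq:cap} against $qt^{q-1}dt$.
\end{proof}

For a finitely supported probability measure $\mu$ on $\partial\Omega$, put
\[
\mu^\delta=\sum_x\frac{\mu(\{x\})}{v(x,\delta)}\,\mathbf 1_{Q(x,\delta)} .
\]
We also put $\kappa=n-2+(3n+8)\eps$ and $L=(n+1)/\eps$.

\begin{thm}\label{thm:weight}
There are $q>n$ and $c>0$ with the following property. For every small $\delta$ and every $\mu$ as above, there is a bounded plurisuperharmonic function $W\ge1$ on $\Omega$ such that
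\begin{enumerate}
\item if $|\rho(y)|<\delta$, then $W^q\ge\mu^\delta(y)$ on the ball with center $y-10\delta\nu(y)$ and radius $c\delta$;
\item $\displaystyle\int_\Omega W^q\br{\rho/\delta}^{-L}\lesssim\delta^{-\kappa}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\tilde Q(x)=B_{2a}(x,\delta)-10\delta\nu(x)$. The corresponding translate of $B_{3a}(x,\delta)$ lies in $\{-14\delta<\rho<-6\delta\}$. The Chern--Levine--Nirenberg inequality in $\B_{3a}$ therefore gives
\begin{equation}\label{eq:capcell}
\capa(\tilde Q(x))\lesssim1 .
\end{equation}
If $y\in Q(x,\delta)$, then $|\nu(y)-\nu(x)|\lesssim\delta^\sigma$, so by \eqref{eq:nbhd} the ball in (1) lies in $\tilde Q(x)$. Thus (1) follows once
\[
W^q\ge g:=\sum_x\frac{\mu(\{x\})}{v(x,\delta)}\,\mathbf 1_{\tilde Q(x)} .
\]

Let $Z$ be the set of $x\in\supp\mu$ with $v(x,\delta)<\delta^{n+(3n+5)\eps}$. Write $g=g_1+g_2$, where $g_2$ is the sum over $Z$. By Lemma \ref{lem:cells}(c), $g\le C\delta^{-n-1}$. Let $t$ run through the powers of $2$ in $[1,C\delta^{-n-1}]$, and define
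\[
W=4^{1/q}\Bigl(1+\sum_{i=1,2}\sum_t t^{1/q}\,|h_{\{g_i>t\}}|\Bigr).
\]
This function is plurisuperharmonic, and $g\le W^q\lesssim\delta^{-n-1}$.

Let $S=\{-\delta^{1-\eps}<\rho<0\}$. By the choice of $L$, the part of the integral in (2) over $\Omega\setminus S$ is bounded. The sum defining $W$ has $O(\log(1/\delta))$ terms. So by Minkowski's inequality it suffices to prove, for each $U=\{g_i>t\}$, that
\begin{equation}\label{eq:goal}
t\int_S|h_U|^q\lesssim\delta^{-\kappa+\eps}.
\end{equation}

For $i=1$, Chebyshev's inequality for the measures $(dd^cu)^n$ and \eqref{eq:capcell} give $t\capa(U)\lesssim\delta^{-n-(3n+5)\eps}$. Then \eqref{eq:goal} follows from Lemma \ref{lem:volcap}.

For $i=2$ we show that $h_U$ is small outside a set of small volume. We may assume $U\ne\emptyset$. Put $s_1=\delta^{1-2\eps}$ and $s_2=\delta^{1-3\eps}$. For $z\in Z$, Lemma \ref{lem:cells}(c) gives
\begin{equation}\label{eq:grow}
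v(z,s_2)\lesssim\delta^{-3(n+1)\eps}v(z,\delta)\le\delta^{n+2\eps}.
\end{equation}
So $(z,s_2)$ is short, and the function
\[
g^*=\sum_{z\in Z}\frac{\mu(\{z\})}{v(z,\delta)}\,\mathbf 1_{B_2(z,s_2)}
\]
has integral $\lesssim\delta^{-3(n+1)\eps}$. Let
\begin{align*}
X&=\{x\in\partial\Omega:B_1(x,s_1)\cap U\ne\emptyset\},\\
X'&=\{x\in\partial\Omega:\operatorname{dist}(x,X)\le\delta\}.
\end{align*}

We claim that for $x\in X'$ the pair $(x,s_1)$ is short and $g^*>t$ on $B_1(x,s_1)$. Choose $x_0\in X$ with $|x-x_0|\le2\delta$, and $y\in B_1(x_0,s_1)\cap U$. Let $z\in Z$ be any point with $y\in\tilde Q(z)$. Consider the four sets
\[
B_1(z,\delta),\quad[y+10\delta\nu(z),\,y],\quad B_1(x_0,s_1),\quad B_1(x,s_1).
\]
The first contains $z$, and each meets the next. By Lemma \ref{lem:engulf} and \eqref{eq:nbhd}, applied in this order, their images under $\Phi_{z,s_2}^{-1}$ all have diameter at most $1/4$. Hence $B_1(x,s_1)\subset B_2(z,s_2)$. Summing over all such $z$ gives $g^*\ge g_2(y)>t$ on $B_1(x,s_1)$. Comparing volumes and using \eqref{eq:grow} gives $v(x,s_1)\lesssim\delta^{n+2\eps}$. This proves the claim.

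Let $Y=\{x-r\nu(x):x\in X',\ 0<r\le c_0s_1\}$, where $c_0<1$ is so small that the segment above $x$ lies in $B_1(x,s_1)$. This set is closed in $\Omega$, and by the claim
\begin{equation}\label{eq:Y}
t|Y|\le\int g^*\lesssim\delta^{-3(n+1)\eps}.
\end{equation}
A point of $U$ is within $14\delta$ of its nearest boundary point, which therefore belongs to $X$. So $U\subset Y$.

Let $y\in\partial Y\cap\Omega$. Either $|\rho(y)|=c_0s_1$, or the boundary point nearest to $y$ lies in $X'\setminus X$, in which case Lemma \ref{lem:barrier} applies. In both cases
\[
|h_U(y)|\lesssim(|\rho(y)|/s_1)^{\eta_0}+s_1^{\eta_0}.
\]
Take $\varphi$ from (F2) with $\eta\le\eta_0$. For a large constant $C$, the negative plurisubharmonic function $b=C(s_1^{-\eta}\varphi-s_1^{\eta})$ satisfies $b\le h_U$ on $\partial Y\cap\Omega$. The function equal to $h_U$ on $Y$ and to $\max\{h_U,b\}$ elsewhere then competes in the definition of $h_U$. Hence $h_U\ge b$ on $\Omega\setminus Y$, and so
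\[
|h_U|\lesssim\delta^{\eps\eta}\qquad\text{on }S\setminus Y .
\]
Choose $q=(n+1)/(\eps\eta)$. Then $t\int_{S\setminus Y}|h_U|^q\lesssim1$, which together with \eqref{eq:Y} proves \eqref{eq:goal}.
\end{proof}

Next we move the weights across the boundary. Cover $\Ob$ by finitely many small balls $V_i$, and choose vectors $\nu_i$ so that one of the following holds for each $i$:
\begin{itemize}
\item $V_i\Subset\Omega$ and $\nu_i=0$;
\item $|\nu_i|=1$, and near $\overline{V_i}$ the function $\rho$ is the signed distance and $|\nu-\nu_i|\le1/10$.
\end{itemize}
The open sets $D_i^\delta=V_i\cap(\Omega+2\delta\nu_i)$ are pseudoconvex, and
\[
V_i\cap\Omega_\delta\subset D_i^\delta\subset\Omega_{2\delta}.
\]
Let $W\ge1$ be bounded and plurisuperharmonic on $\Omega$. For $y\in D_i^\delta$, let $[W]_i^\delta(y)$ be the $q$th power of the average of $W$ over the ball with center $y-4\delta\nu_i$ and radius $\delta$.

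\begin{lem}\label{lem:local}
The function $-\log[W]_i^\delta$ is continuous and plurisubharmonic on $D_i^\delta$, and:
\begin{enumerate}
\item $[W]_i^{\delta'}\asymp[W]_j^\delta$ on $D_i^{\delta'}\cap D_j^\delta$, if $\theta\delta\le\delta'\le\delta$;
\item $\displaystyle\int_{D_i^\delta}[W]_i^\delta\br{\rho/\delta}^{-L}\lesssim\int_\Omega W^q\br{\rho/\delta}^{-L}$;
\item if $W$ satisfies Theorem \ref{thm:weight}(1), then $[W]_i^\delta\gtrsim\mu^\delta$ on $D_i^\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
Averages of translates of $W$ are plurisuperharmonic. The balls involved have distance at least $\delta/2$ from $\partial\Omega$, so (1) and (3) follow from (F4). Part (2) follows from Jensen's inequality and Fubini's theorem, because $\br{\rho/\delta}$ changes by a bounded factor over distances $\lesssim\delta$.
\end{proof}

\section{H\"older estimates}\label{sec:holder}

Given $\gamma$, fix an integer $M>\gamma+1+L/2$ and put $c_l=(-1)^{l+1}\binom Ml$. Then
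\begin{equation}\label{eq:diff}
\sum_{l=1}^Mc_lR(l)=R(0)\qquad\text{for every polynomial $R$ of degree less than }M.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume that $\beta$ and $\gamma$ are not integers. Choose $\eps$ so small that $\beta':=\gamma-\kappa/2>\beta$.

\smallskip\emph{Step 1: local approximation of the data.} Extend $f=\sum f_ld\bar z_l$ to a compactly supported form of class $C^\gamma$. Solve $\Delta u_0=4\sum\partial f_l/\partial z_l$ by the Newton potential, so that $u_0\in C^{\gamma+1}(\Ob)$ with a corresponding bound. After subtracting $\db u_0$ and normalizing, we may assume that
\begin{equation}\label{eq:div}
\|f\|_{C^\gamma(\Ob)}\le1,\qquad\sum\partial f_l/\partial z_l=0\quad\text{in }\Omega .
\end{equation}
Since $\db f=0$, the coefficients of $f$ are then harmonic. Hence $|\nabla^rf|\lesssim|\rho|^{\gamma-r}$ for integers $r>\gamma$.

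On $D_i^\delta$ define the smooth $\db$-closed form
\[
f_i^\delta(y)=\sum_{l=1}^Mc_lf(y-4l\delta\nu_i).
\]
As $\delta\to0$, it tends to $f$ uniformly on $V_i\cap\Omega$. On $D_i^{\theta\delta}\cap D_j^\delta$ we have
\begin{equation}\label{eq:data}
\delta^r\,|\nabla^r(f_i^{\theta\delta}-f_j^\delta)|\lesssim\delta^\gamma\br{\rho/\delta}^{\gamma-M},\qquad0\le r\le M.
\end{equation}
Indeed, the convex hull of the points at which $f$ is evaluated has diameter $\lesssim\delta$, and $-\rho\gtrsim\delta+|\rho(y)|$ on it. Replace $\nabla^rf$ by its Taylor polynomial of degree $M-1$ at one of these points. By \eqref{eq:diff} the two sums then agree, and the Taylor remainder gives \eqref{eq:data}.

\smallskip\emph{Step 2: the iteration.} Fix $\chi_i\in C_c^\infty(V_i)$ with $\sum\chi_i=1$ near $\Ob$, and fix a small $\delta_0$. Let $\delta_k=\theta^k\delta_0$, and abbreviate $D_i^k=D_i^{\delta_k}$ and $f_i^k=f_i^{\delta_k}$. Note that $D_i^{k+1}\subset\Omega_{\delta_k}$.

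Given $J\ge1$, let $\mathcal A$ be the set of all systems of smooth functions $u_i^k\in L^2(D_i^k)$, $0\le k\le J$, such that $\db u_i^k=e_i^k$. Here $e_i^0=f_i^0$ and
\begin{equation}\label{eq:rec}
e_i^{k+1}=\sum_j\chi_j\,(f_i^{k+1}-f_j^k)-\sum_ju_j^k\,\db\chi_j\qquad\text{on }D_i^{k+1}.
\end{equation}
The set $\mathcal A$ is convex. The functions $u^k=\sum_j\chi_ju_j^k$ are smooth on $\Omega_{\delta_k}$, and induction shows that
\begin{equation}\label{eq:error}
e_i^k=f_i^k-\db(u^0+\dots+u^{k-1}).
\end{equation}
In particular $e_i^k$ is $\db$-closed, however the earlier solutions were chosen. All constants below are independent of $J$.

\smallskip\emph{Step 3: weighted estimates.} Let $\mu_k$ be probability measures on $\mathcal N_{\delta_k}$ for $0\le k\le J$. Let $W^{(k)}$ be given by Theorem \ref{thm:weight} for $\mu_k$ and $\delta_k$. Put
\[
A=2\theta^{-(L+\kappa)/q},\qquad W_k=\sum_{l=k}^JA^{k-l}W^{(l)},\qquad w_i^k=[W_k]_i^{\delta_k}.
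\]
For $l\ge k$ we have $\br{\rho/\delta_k}^{-L}\le\theta^{(k-l)L}\br{\rho/\delta_l}^{-L}$. So Minkowski's inequality, Theorem \ref{thm:weight}(2) and Lemma \ref{lem:local}(2) give
\begin{equation}\label{eq:mass}
\int_{D_i^k}w_i^k\br{\rho/\delta_k}^{-L}\lesssim\delta_k^{-\kappa}.
\end{equation}
Since $W_{k+1}\le AW_k$, Lemma \ref{lem:local}(1) gives $w_i^{k+1}\lesssim w_j^k$ wherever both are defined.

Let $t>0$. By (F1) we can choose the $u_i^k$ successively so that
\[
\int_{D_i^k}|u_i^k|^2w_i^ke^{-t|z|^2}\le\frac1t\int_{D_i^k}|e_i^k|^2w_i^ke^{-t|z|^2}.
\]
Let $E_k$ be the sum over $i$ of the integrals on the right. From \eqref{eq:data}, \eqref{eq:rec} and \eqref{eq:mass} we get
\[
E_0\le C,\qquad E_{k+1}\le C\delta_k^{2\beta'}+\frac Ct\,E_k,
\]
with $C$ independent of $t$. Fix $t$ so that $C/t\le\theta^{2\beta'}/2$. Then $E_k\lesssim\delta_k^{2\beta'}$.

Consider the following convex functions on $\mathcal A$, where $0\le k\le J$ and $x\in\mathcal N_{\delta_k}$:
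\[
F_{k,x}=\frac{\delta_k^{-2\beta'}}{v(x,\delta_k)}\sum_i\int_{Q(x,\delta_k)\cap V_i}|u_i^k|^2,\qquad F_*=\delta_J^{-2\beta'}\sum_i\int_{D_i^J}|e_i^J|^2 .
\]
By Lemma \ref{lem:local}(3), the system just constructed satisfies $\sum_x\mu_k(\{x\})F_{k,x}\lesssim1$ for every $k$. It also satisfies $F_*\lesssim1$, since $w_i^J\ge1$. The measures $\mu_k$ were arbitrary. So Lemma \ref{lem:minimax} provides a single system in $\mathcal A$ with
\begin{equation}\label{eq:all}
F_*\lesssim1\quad\text{and}\quad F_{k,x}\lesssim1\quad\text{for all $k$ and }x.
\end{equation}

\smallskip\emph{Step 4: pointwise estimates.} For this system, let $S_k$ be the supremum of $\delta_k^r|\nabla^ru_i^k(y)|$ over all $i$, all $r\le M$, and all $y\in\supp\chi_i$ with $|\rho(y)|<\theta\delta_k$. Put $S_{-1}=1$. By \eqref{eq:data} and \eqref{eq:rec},
\[
\delta_k^r|\nabla^re_i^k|\lesssim\delta_k^\gamma+S_{k-1}\qquad\text{on }V_i\cap\{|\rho|<\delta_k\},\quad r\le M .
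\]
Let $y$ be as in the definition of $S_k$. By \eqref{eq:net}, the ball of radius $\theta\delta_k$ about $y$ is covered by cells $B_{a/2}(x,\delta_k)$ with $x\in\mathcal N_{\delta_k}$. For those cells that meet the ball we have $Q(x,\delta_k)\subset V_i$, because $\delta_0$ is small. So \eqref{eq:point} and \eqref{eq:all} bound $u_i^k$ on this ball, and (F5), rescaled to the ball, bounds its derivatives at $y$. We obtain
\[
S_k\le C\delta_k^{\beta'}+C\delta_k^\sigma S_{k-1}.
\]
Since $\delta_k^\sigma\to0$, it follows that $S_k\lesssim\delta_k^{\beta'}$. By interpolation, $\|u^k\|_{C^\beta(\partial\Omega)}\lesssim\delta_k^{\beta'-\beta}$.

\smallskip\emph{Step 5: passage to the limit.} For each $J$ we have found a function $G_J=u^0+\dots+u^{J-1}\in C^\infty(\Ob)$ with $\|G_J\|_{C^\beta(\partial\Omega)}\lesssim1$. By \eqref{eq:error} and \eqref{eq:all}, $\db G_J\to f$ in $L^2(\Omega)$. By \eqref{eq:div}, $\Delta G_J\to0$ in $W^{-1,2}(\Omega)$. So the difference between $G_J$ and the harmonic extension of its boundary values tends to $0$ in $W_0^{1,2}(\Omega)$.

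Along a subsequence, the boundary values converge uniformly to a function whose norm in $C^\beta(\partial\Omega)$ is $\lesssim1$. Let $u$ be the harmonic extension of this function. Then $G_J\to u$ in $L^2(\Omega)$ along the subsequence, so $\db u=f$. The Schauder estimate for the Dirichlet problem gives $\|u\|_{C^\beta(\Ob)}\lesssim1$.
\end{proof}

The next example shows that the number $(n-2)/2$ is correct. Singular complex curves also underlie Du's counterexample \cite{Du}.

\begin{exa}\label{ex:sharp}
Let $n\ge3$ and $m=n-1$, and let $D>d\ge3$ be integers. Put $F=(z_j^d-z_m^d)_{j<m}$ and
\[
\Omega=\{|w+1|^2+|F(z)|^2+|z|^{2D}<1\},\qquad k=(m-1)(d-1)-1 .
\]
The zero set of $F$ consists of the lines through the points $\omega=(\omega_1,\dots,\omega_{m-1},1)$ with $\omega_j^d=1$. Every holomorphic homogeneous polynomial $R$ of degree $k$ satisfies
\begin{equation}\label{eq:CB}
\sum_\omega\omega_1\cdots\omega_{m-1}R(\omega)=0,
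\end{equation}
since a monomial can contribute only if it is divisible by $(z_1\cdots z_{m-1})^{d-1}$.

Choose $\chi\in C^\infty(\C^m)$ with the following properties for $|z|\ge1$: it is positively homogeneous of degree $k$, equals $z_m^k$ in a conic neighborhood of the line through $(1,\dots,1)$, and vanishes in conic neighborhoods of the other lines. For large $\lambda$ put
\[
\psi=\chi(\lambda^{1/(2d)}z)\,e^{\lambda w},\qquad f=\db\psi .
\]
On $\Omega$ we have $|e^{\lambda w}|\le\exp(-|F(\lambda^{1/(2d)}z)|^2/2)$. On the part of $\supp\db\chi$ outside the unit ball we have $|F|\gtrsim|z|^d$. Hence $\|f\|_{C^\gamma(\Ob)}\lesssim\lambda^{\gamma+1/(2d)}$.

If $\db u=f$, then $\psi-u$ is holomorphic. The slice $\{w=-1/\lambda\}$ of $\Ob$ contains in its interior the disks $\{\zeta\omega:|\zeta|\le r\}$, where $r=c\lambda^{-1/(2D)}$. Apply \eqref{eq:CB} to the part of degree $k$ in the Taylor series of $\psi-u$ on this slice, and compute its values as Fourier coefficients on the circles $|\zeta|=r$. This gives $\sup|u|\gtrsim\lambda^{k/(2d)}r^k$. So an estimate $\sup|u|\lesssim\|f\|_{C^\gamma}$ forces
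\[
\gamma\ge\frac{k-1}{2d}-\frac k{2D}.
\]
With $D=d^2$, the right-hand side tends to $(n-2)/2$ as $d\to\infty$.
\end{exa}

\section{Holomorphic approximation}

When $\Ob$ has good Stein neighborhoods, no iteration is needed. A plurisubharmonic defining function gains another half derivative, because the error made by pushing $f$ along a suitable normal field is then controlled by the complex Hessian.

\begin{proof}[Proof of Theorem \ref{thm:B}]
In case (2), let $r$ be the plurisubharmonic defining function, and let $D=\{r<c'\delta\}$ with $c'$ a small constant. In case (1), let $r=\rho$, and let $D$ be given by uniform H-convexity. In both cases $D$ is pseudoconvex and $\Omega_{c\delta}\subset D\subset\Omega_\delta$. We take the constant $a$ of Section \ref{sec:cells} so small that $Q(x,\delta)\subset D$ for all $x\in\partial\Omega$.

\smallskip\emph{Step 1: a smooth approximant.} Let $X:\C^n\to\C^n$ be smooth, with $X_j=K\,r_{\bar z_j}/\sum_l|r_{z_l}|^2$ near $\partial\Omega$. Thus $\partial r(X)=K$ near $\partial\Omega$. If the constant $K$ is large, then
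\[
g(y)=\sum_{l=1}^Mc_lf\bigl(y-l\delta X(y)\bigr)
\]
is smooth on $\Omega_\delta$. On $\Ob$, the function $g-f$ is a difference of order $M$ of $f$, so $|g-f|\lesssim\delta^\gamma$ there.

For fixed $y$, the function $G_y(z)=\sum_ll\,c_lf(z-l\delta X(y))$ is holomorphic in $z$, and
\begin{equation}\label{eq:dg}
\db g(\bar\xi)=-\delta\,\partial G_y\bigl(\db X(\bar\xi)\bigr)\qquad\text{at }y.
\end{equation}
Put $d=\delta+|\rho(y)|$, and suppose first that $y$ is near $\partial\Omega$. Consider the complex disks centered at $y$ of radius $cd$ in any direction, and those of radius $cd^{1/2}$ in the directions of $\ker\partial r(y)$. For $z$ in these disks and real $l\in[1,M]$, Taylor's formula gives $-r(z-l\delta X(y))\gtrsim d$. By \eqref{eq:diff}, the sum defining $G_y$ annihilates polynomials of degree at most $M-2$. Hence $|G_y|\lesssim\delta^{M-1}d^{\gamma-M+1}$ on these disks. By Cauchy's estimate, at $y$,
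\[
|\partial G_y(\zeta)|\lesssim\delta^{M-1}d^{\gamma-M}\bigl(|\partial r(\zeta)|+d^{1/2}|\zeta|\bigr),\qquad\zeta\in\C^n.
\]
Away from $\partial\Omega$ the same bound holds trivially. In particular, by \eqref{eq:dg},
\begin{equation}\label{eq:e1}
|\db g|\lesssim\delta^\gamma\br{\rho/\delta}^{\gamma-M}.
\end{equation}

Differentiating $\partial r(X)=K$ gives $\partial r(\db X(\bar\xi))=-\sum r_{z_j\bar z_k}X_j\bar\xi_k$ near $\partial\Omega$. In case (2) this is $O(Hr(\xi)^{1/2})$, by the Cauchy--Schwarz inequality. So in that case
\begin{equation}\label{eq:e2}
|\db g(\bar\xi)|^2\lesssim\delta^{2\gamma+1}\br{\rho/\delta}^{2\gamma+1-2M}\Bigl(\frac{Hr(\xi)}{\delta+|\rho|}+|\xi|^2\Bigr).
\end{equation}

\smallskip\emph{Step 2: a global weight.} Let $\mu$ be a probability measure on $\mathcal N_\delta$, and let $W$ be given by Theorem \ref{thm:weight}. By Lemma \ref{lem:local}(1), the plurisubharmonic functions $\Psi_i=-\log[W]_i^\delta$ on $V_i\cap\Omega_\delta$ differ by at most a constant $C_1$ on overlaps. We glue them as in \cite{FW}. Choose $\eta_i\in C_c^\infty(V_i)$ with $0\le\eta_i\le1$ and $\max_i\eta_i=1$ near $\Ob$. Put
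\[
\Psi(z)=\max_{i:\,z\in V_i}\bigl\{\Psi_i(z)+(C_1+1)\eta_i(z)\bigr\}+C_2|z|^2 .
\]
The $i$th term does not attain the maximum near $\partial V_i$. So $\Psi$ is plurisubharmonic on $\Omega_\delta$ if $C_2$ is a large constant. Theorem \ref{thm:weight} and Lemma \ref{lem:local} give
\[
e^{-\Psi}\gtrsim1+\mu^\delta,\qquad\int_{\Omega_\delta}e^{-\Psi}\br{\rho/\delta}^{-L}\lesssim\delta^{-\kappa}.
\]

\smallskip\emph{Step 3: the correction.} We solve $\db u=\db g$ on $D$ by (F1). In case (1) we take $\phi=|z|^2$ and use \eqref{eq:e1}. In case (2) we take $\phi=|z|^2-\log(2c'-r/\delta)$. Then $e^{-\phi}\asymp\br{\rho/\delta}$ on $D$, and $H\phi$ dominates the last factor in \eqref{eq:e2}. By the choice of $M$, we obtain
\[
\int_D|u|^2e^{-\Psi}\lesssim\delta^{2\beta'},\qquad
\beta'=\begin{cases}\gamma-\kappa/2&\text{in case (1)},\\ \gamma-(\kappa-1)/2&\text{in case (2)}.\end{cases}
\]
If $\eps$ was chosen small enough, then $\beta<\beta'<\gamma$.

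Since $\mu$ was arbitrary, Lemma \ref{lem:minimax} gives a single solution $u$ with
\[
\frac1{v(x,\delta)}\int_{Q(x,\delta)}|u|^2\lesssim\delta^{2\beta'}\qquad\text{for all }x\in\mathcal N_\delta .
\]
By \eqref{eq:point}, \eqref{eq:net} and \eqref{eq:e1}, we have $|u|\lesssim\delta^{\beta'}$ on $\partial\Omega$. The function $g-u$ is holomorphic on $\Omega_{c\delta}$, and $|f-(g-u)|\lesssim\delta^{\beta'}$ on $\partial\Omega$. By the maximum principle the same bound holds on $\Ob$. Replacing $\delta$ by $\delta/c$ completes the proof.
\end{proof}

\end{document}
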